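\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{proposition}[prop]{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}

\begin{document}

\title{F\o lner balls in groups of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a subsequence of the balls of a finitely generated group of
exponential growth can be a F\o lner sequence. This answers a question of
Tessera. For every real number $\omega>1$, we construct a Cayley graph of growth
rate exactly $\omega$ in which, for infinitely many $n$, the sphere of radius
$n+1$ is at most $n^{-1/30}$ times as large as the ball of radius $n$.
The groups are built so that word length is governed by a sum of counters.
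\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $S$, and let $B(n)$ be
the set of elements of word length at most $n$. The growth rate of $(G,S)$ is
\begin{equation*}
\omega(G,S):=\lim_{n\to\infty}|B(n)|^{1/n},
\end{equation*}
and $G$ has exponential growth if this number exceeds $1$.
A sequence of balls $(B(n_i))$ is a F\o lner sequence if
$|B(n_i+1)|/|B(n_i)|$ tends to $1$.

If the growth is subexponential, then some subsequence of the balls is F\o lner.
This is the usual proof that such groups are amenable.
If the growth is polynomial, then the whole sequence is F\o lner, by Gromov's
theorem and the work of Pansu~\cite{pansu}. In this case Tessera~\cite{tessera}
gave the estimate $|B(n+1)|/|B(n)|\le 1+Cn^{-\delta}$, for some positive
constants $C$ and $\delta$.

If the growth is exponential, then the whole sequence of balls is certainly not
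F\o lner, and it is natural to expect that no subsequence is either.
This is asserted in Nevo's survey~\cite{nevo}, where the corresponding theorem
for connected solvable Lie groups is credited to Pittet~\cite{pittet}.
Tessera observed that a published proof for finitely generated groups is
erroneous, and asked the following~\cite[Section~4]{tessera}.
If $G$ has exponential growth, must there be a constant $c>0$ such that
\begin{equation*}
|B(n+1)\setminus B(n)|\ge c\,|B(n)| \qquad\text{for all $n$?}
\end{equation*}
For non-amenable groups this is automatic. The ratio of consecutive balls is
known not to converge in general~\cite{grigorchuk_harpe}, but in the standard
example, $\Z/2*\Z/3$, it stays away from $1$.

We show that the answer is no, whatever the growth rate.

\begin{theorem*}
For every real number $\omega>1$, there is a group $G$ with a finite symmetric
generating set $S$ such that $\omega(G,S)=\omega$ and
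\begin{equation*}
|B(n+1)|\le\big(1+n^{-1/30}\big)\,|B(n)|
\qquad\text{for infinitely many $n$.}
\end{equation*}
\end{theorem*}

Thus having a F\o lner sequence of balls does not characterise subexponential
growth, even if one demands the kind of decay found in polynomial growth.

The theorem also says that every real number greater than $1$ is a growth rate.
Erschler~\cite{erschler} proved that there are continuum many growth rates.
In our construction $|S|$ is bounded as long as $\omega$ is, so the growth rates
of groups with a suitable fixed number of generators contain an interval.

We have not tried to optimise the exponent $1/30$. The next proposition shows
that one cannot do better than a power of $n$, and that the F\o lner radii have
to be sparse.

\begin{proposition*}
Let $G$ have exponential growth. Then $|B(n+1)|/|B(n)|\ge1+1/(2n+1)$ for all
$n$. If $(B(n_i))$ is a F\o lner sequence, then the set of radii $n_i$ has
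density zero.
\end{proposition*}

Since $\log|B(n)|=n\log\omega+o(n)$, the phenomenon we are looking for lies
entirely in the error term. Estimates of word length that hold only up to a
multiplicative constant cannot detect it.

Our focus on precise word length is suggested by Walsh's study of the Artin groups of dihedral
type~\cite{walsh}. He writes the word length as a sum $\sum|p_j|$ of integer
counters, of which each generator changes only one. A word is then geodesic
precisely when none of its letters is wasted, and fine information about the
metric, such as the Busemann points, can be obtained by looking at the counters
separately. In our groups too, word length is governed by a sum of
counters.

More precisely, we construct groups $G=G_0,G_1,G_2,\dots$. An element of $G$ is
determined by a permutation of $D_k$ points and by $D_k$ elements of $G_k$,
called its sections. The counters are the lengths of the sections. Up to
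additive errors, a word of length $n$ can bring their sum to $n/\lambda_k$ and
no further. Here $\lambda_k$ tends to infinity. The group nevertheless has
exponential growth, because the generating set of $G_k$ has size exponential in
$\lambda_k$. For certain $k$, we arrange that the growth of $G_k$ almost stops
over a range of radii much longer than the additive errors. We then show that
nothing is gained by redistributing length among the counters, so that $G$
inherits this pause.

Several of the ingredients are not ours. Defining a group by a sequence of
wreath recursions that contract the total length of the sections is due to
Grigorchuk~\cite{grigorchuk}. Varying the recursion at widely separated scales
was used in~\cite{bartholdi_erschler,brieussel,kassabov_pak} to produce groups of
prescribed or oscillating intermediate growth. Those results control growth up
to rescaling of the radius. The parity condition on our gates is modelled on
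the Klein four-group in Grigorchuk's construction, and counting the journeys of
points across a linear Schreier graph is an idea of
Nekrashevych~\cite{nekrashevych}. The proofs below do not rely on any of these
papers.

Our theorem concerns one generating set of each group. We do not know whether a
group of exponential growth can have a F\o lner sequence of balls for every
generating set, or whether there is a finitely presented example.

\section{The groups}
\label{sec:groups}

Permutations act on the right. An element $g$ of a wreath product
$H\wr\Sym(X)$ consists of a permutation $x\mapsto xg$ of $X$ and of
\emph{sections} $g_x\in H$, with $(gh)_x=g_xh_{xg}$.
We call the points of $X$ positions, and imagine a \emph{token} on each of them,
named after the position where it starts. When a word is read, each letter
gives every token the section at its current position and then moves it.
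The section of the word at $x$ is the product of what token $x$ has received.

Our groups are defined by a sequence of \emph{levels} $k=0,1,2,\dots$.
Level $k$ has a set $X_k$ of $d_k$ positions, partitioned into \emph{rooms}
$R_0,\dots,R_\ell$. Each room other than $R_0$ has two positions.
There are $\ell$ disjoint transpositions, called \emph{gates}, the $j$th of which
exchanges a position in $R_{j-1}$ with a position in $R_j$.
The position in $R_\ell$ that no gate moves is the \emph{far dock}.
Some of the positions in $R_0$ that no gate moves are \emph{home docks}.
The level also has a group $P_k$ of permutations preserving each room, a group
$U_k$ consisting of products of gates, and a \emph{rate} $\rho_k$.
We use three kinds of level.
\begin{itemize}
\item
An \emph{amplifier} has $\ell=3$ and $|R_0|=8$, so that $d_k=14$.
It has six home docks. The group $P_k$ consists of all permutations preserving
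each room, and $U_k$ of all products of an even number of gates.
The rate is $2/3$.
\item
A \emph{throttle} has an odd number $\ell\ge3$ of gates, $|R_0|=2$, and one home
dock. The groups $P_k$ and $U_k$ are defined as for an amplifier.
The rate is $1-1/\ell$.
\item
A \emph{belt} has $|R_0|=2$ and one home dock. The group $P_k$ is generated by
the involution that swaps the two positions of every room, and $U_k$ by the
product of all the gates. The rate is $1$.
\end{itemize}
Define
\begin{equation*}
D_k:=d_0\cdots d_{k-1}
\qquad\text{and}\qquad
\lambda_k:=(\rho_0\cdots\rho_{k-1})^{-1}.
\end{equation*}

The levels are arranged in \emph{stages} $i=1,2,\dots$.
Stage $i$ consists, in order, of $K_i$ amplifiers, a belt, a throttle with
$\ell_i:=2^i+1$ gates, and a second belt. If the first belt is level $k$, then
both belts have $D_k^2$ positions. The integers $K_i$ will be chosen in
Section~\ref{sec:growth}. For now we assume only that
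$(3/2)^{K_i}\ge(\ell_i+2)^2$.

Let $\mu_k$ be $3/2$ raised to the number of amplifiers among the levels
$0,\dots,k-1$. Then $\mu_k\le\lambda_k\le D_k$, and $\lambda_k/\mu_k$ converges
to $\Lambda:=\prod_{i\ge1}(1+2^{-i})$.

Fix $\omega>1$. Let $F:=\Sym(8)$ and $\xi:=\Lambda\log\omega/\log|F|$.
We set $A_k:=F^{r_k}$, where
\begin{equation*}
r_k:=\begin{cases}
\lceil\xi\mu_k+60\sqrt{\mu_k}\rceil,
   &\text{if $k=0$ or level $k-1$ is an amplifier},\\
r_{k-1}-(\ell_i+2),
   &\text{if level $k-1$ is a belt or throttle of stage $i$}.
\end{cases}
\end{equation*}
Our assumption on the $K_i$ gives
\begin{equation}
\label{eqn:rbounds}
\xi\mu_k+57\sqrt{\mu_k}\le r_k\le\xi\mu_k+61\sqrt{\mu_k}
\qquad\text{for all $k$.}
\end{equation}
In particular,
\begin{equation}
\label{eqn:limit}
\lim_{k\to\infty}\frac{\log|A_k|}{\lambda_k}=\log\omega.
\end{equation}
If level $k$ is an amplifier, let $s_k:=\lfloor(r_k-6)/2\rfloor$.
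By~(\ref{eqn:rbounds}),
\begin{equation*}
3s_k\ge\tfrac32(r_k-7)\ge\tfrac32\xi\mu_k+75\sqrt{\mu_k}\ge r_{k+1}.
\end{equation*}
For $j\in\{1,2,3\}$, let $\iota_j:F^{s_k}\to A_{k+1}$ be the inclusion of the
$j$th factor of $(F^{s_k})^3$ followed by the projection onto the first
$r_{k+1}$ coordinates. Every element of $A_{k+1}$ has the form
$\iota_1(f)\iota_2(f')\iota_3(f'')$.

Let $\Gamma_k:=P_k*A_k$. We define a homomorphism
$\Gamma_k\to\Gamma_{k+1}\wr\Sym(X_k)$ as follows.
The elements of $P_k$ act as the permutations they are, with trivial sections.
Call the last six coordinates of $A_k$ its \emph{control coordinates} if level
$k$ is an amplifier, and the last $\ell_i+2$ if it is a belt or throttle of
stage $i$. In each case, $U_k\times P_{k+1}$ is a product of at most this many
copies of $F$ and $\Z/2$. So we may fix a homomorphism from the control
coordinates onto $U_k\times P_{k+1}$. Suppose that it sends those of $a\in A_k$
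to $(\gamma,p)$. Then the permutation of $a$ is $\gamma$, and its sections are
these:
\begin{itemize}
\item
at the far dock, the section is $p$;
\item
at the home dock of a belt or throttle, the section is the element of $A_{k+1}$
formed by the first $r_{k+1}$ coordinates of $a$;
\item
in an amplifier, we index the home docks by $\{1,2\}\times\{1,2,3\}$ and write
the first $2s_k$ coordinates of $a$ as $(f_1,f_2)\in(F^{s_k})^2$.
The section at the dock $(h,j)$ is $\iota_j(f_h)$;
\item
all other sections are trivial.
\end{itemize}
Since gates do not move docks, this is a homomorphism.
We say that $a$ \emph{opens} the gates occurring in $\gamma$.
Note that $\gamma$, $p$, and the coordinates sent to the home docks can be
prescribed independently.

Iterating, we get homomorphisms
$\Gamma_k\to\Gamma_j\wr\Sym(X_k\times\dots\times X_{j-1})$ for all $j>k$.
Their kernels increase with $j$. We define $G_k$ to be the quotient of
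$\Gamma_k$ by the union of these kernels. An element lies in this union if and
only if its permutation of $X_k$ is trivial and each of its sections is trivial
in $G_{k+1}$. So we have an embedding
\begin{equation*}
G_k\hookrightarrow G_{k+1}\wr\Sym(X_k).
\end{equation*}

\begin{lemma}
\label{lem:faithful}
If level $k$ is an amplifier, then the image of $A_k$ in $G_k$ has at least
$|F|^{r_k-7}$ elements.
\end{lemma}
\begin{proof}
Let $k'$ be the next amplifier. By~(\ref{eqn:rbounds}), we have $r_{k'}\ge r_k$,
and so $s_k\le r_{k'}-7$. Let $a\in A_k$ be non-trivial and supported in the
first $r_k-7$ coordinates. Then $f_h\neq1$ for some $h$. The section
$\iota_1(f_h)$ is non-trivial and supported in the first $s_k$ coordinates.
Any levels between $k$ and $k'$ pass these coordinates on unchanged at the home
dock. So $a$ has a section in $A_{k'}$ that is non-trivial and supported in the
first $r_{k'}-7$ coordinates. Repeating the argument, we see that $a$ lies in
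none of the kernels.
\end{proof}

A word $p_0a_1p_1\cdots a_np_n$, with each $p_t\in P_k$ and each $a_t\in A_k$,
is said to have $n$ \emph{steps}, the $t$th step being $a_t$. Letters are allowed
to be trivial. Let $B_k(n)$ be the set of elements of $G_k$ represented by such
words, and let
\begin{equation*}
u_k(n):=\log|B_k(n)|.
\end{equation*}
This function is non-decreasing and subadditive. For $n\ge1$, the set $B_k(n)$
is the ball of radius $n$ with respect to the finite symmetric generating set
$B_k(1)$. The group in our main theorem is $G:=G_0$, with $S:=B_0(1)$.

For $m\ge1$, let $C_k(m)\subset B_k(m)$ be the set of elements represented by
words with $p_0=p_m=1$, and let $C_k(0):=\{1\}$. Clearly
\begin{equation}
\label{eqn:core}
|C_k(m)|\ge|B_k(m)|/|P_k|^2.
\end{equation}

\section{Word length}
\label{sec:length}

We now introduce the counters. Take a word at level $k$ and a token $x$, and
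list the steps at which $x$ is on a dock. A \emph{visit} of $x$ is a maximal run
of consecutive entries of this list at which the dock is a home dock.
We denote by $m_x$ the number of visits of $x$.

\begin{lemma}
\label{lem:upper}
Let $g\in G_k$ be represented by a word with $n$ steps. Then $m_x\le n$ and
$g_x\in B_{k+1}(m_x)$ for each token $x$, and
\begin{equation*}
\sum_{x\in X_k}m_x\le\rho_kn+d_k.
\end{equation*}
\end{lemma}
\begin{proof}
A token receives letters of $A_{k+1}$ during its visits and letters of $P_{k+1}$
outside them. This gives the first two statements.

Let $o_j$ be the number of steps that open the $j$th gate. Between two
consecutive visits, a token returns from the far dock to $R_0$, and so passes
through every gate in the direction of $R_0$. Each opening lets exactly one
token through in this direction. Therefore $\sum_x(m_x-1)\le o_j$ for each $j$.
On the other hand, a step opens at most $\rho_k\ell$ of the $\ell$ gates: in an
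amplifier or throttle, $\ell$ is odd and the number opened is even.
So $o_j\le\rho_kn$ for some $j$.
\end{proof}

The next lemma shows that the rate $\rho_k$ is attained, whichever sections we
ask for, provided the counters are equal.

\begin{lemma}
\label{lem:lower}
If $m\ge1$ and $n\ge d_km/\rho_k$, then
\begin{equation*}
u_k(n)\ge d_k\big(u_{k+1}(m)-\log|A_{k+1}|-2\log|P_{k+1}|\big).
\end{equation*}
\end{lemma}
\begin{proof}
Choose any $g_x\in C_{k+1}(m)$ for each $x\in X_k$. By~(\ref{eqn:core}), it
suffices to find a word with at most $n$ steps whose section at each $x$ lies in
$g_xA_{k+1}$.

Suppose first that level $k$ is a belt or throttle. Number the positions
$1,\dots,d$ so that $R_j=\{2j+1,2j+2\}$ and the $j$th gate is $(2j,2j+1)$.
The docks are then $1$ and $d$. The \emph{sweep} starting at step $t$ swaps the
room $R_j$ just before step $t+j$, for $0\le j\le\ell$, and opens gate $j+1$ at
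step $t+j$, for $0\le j<\ell$. It performs the transpositions
$(1,2),(2,3),\dots,(d-1,d)$ in this order. So it carries the token on the home
dock to the far dock and moves every other token down by one.

In a belt, start a sweep at every $t\in\Z$. In a throttle, start one at every
$t\in\Z$ not divisible by $\ell$, so that each step opens exactly $\ell-1$ gates.
In both cases, the required permutations belong to $P_k$ and $U_k$.
A sweep performs $(y,y+1)$ only after the earlier sweeps have finished with the
positions $y$ and $y+1$. Hence the tokens follow the same routes as if the sweeps
took place one after another. In particular, the tokens on the home dock at the
successive starting steps run cyclically through all $d$ tokens, and between two
of its turns each token spends a step on the far dock.

Keep the steps $1,\dots,n$ of this schedule. At least $\rho_kn\ge dm$ of them are
starting steps, so every token has at least $m$ turns. The letters delivered at
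the two docks may be chosen freely. We give each token $x$ the letters of $g_x$
in order, and make all other deliveries trivial.

Suppose now that level $k$ is an amplifier. We work in rounds of three steps.
At the beginning of a round, label the tokens by the integers modulo $14$ so that
the rooms contain
\begin{equation*}
\{1,\dots,8\},\qquad\{9,14\},\qquad\{10,11\},\qquad\{12,13\}.
\end{equation*}
Since the rooms may be rearranged freely between steps, we can make the following
exchanges:
\begin{equation*}
\begin{array}{lll}
\text{first step:}&1\leftrightarrow9\text{ at gate }1,\quad
   &14\leftrightarrow10\text{ at gate }2;\\
\text{second step:}\quad&1\leftrightarrow11\text{ at gate }2,
   &14\leftrightarrow12\text{ at gate }3;\\
\text{third step:}&2\leftrightarrow10\text{ at gate }1,
   &1\leftrightarrow13\text{ at gate }3.
\end{array}
\end{equation*}
The rooms then contain $\{3,\dots,10\}$, $\{11,2\}$, $\{12,13\}$, and $\{14,1\}$.
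We subtract $2$ from every label and begin the next round.

We put token $12$ on the far dock at the first step of the round, and token $13$
at the second. At the $j$th step, we put tokens $3$ and $4$ on the docks $(1,j)$
and $(2,j)$, and tokens $5,\dots,8$ on the other four home docks.
We say that tokens $3$ and $4$ are \emph{served} in this round.
By choosing $f_1$ and $f_2$ at each of the three steps, we can give them any two
elements of $A_{k+1}$. Meanwhile, tokens $5,\dots,8$ receive unwanted letters of
$A_{k+1}$.

From round to round, the label of a token runs through one of the cycles
\begin{equation*}
(3,1,13,11,9,7,5)\qquad\text{and}\qquad(4,2,14,12,10,8,6).
\end{equation*}
So, after being served, a token can first be given any letter of $P_{k+1}$, and
then it receives unwanted letters, which we cancel when it is next served.
In $7m$ rounds every token is served $m$ times, and so we can give each token $x$
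the letters of $g_x$ in order. We make all other deliveries at the far dock
trivial. The only error comes from the unwanted letters following the last
service, and it lies in $A_{k+1}$. The number of steps used is
$21m=d_km/\rho_k$.
\end{proof}

Combining these two lemmas, we can compare the growth of $G$ with that of $G_k$.
Let $\kappa:=6(\xi+61)\log|F|$.

\begin{proposition}
\label{prop:compare}
Let $k\ge1$, and write $D:=D_k$ and $\lambda:=\lambda_k$. For every $n$,
\begin{equation}
\label{eqn:upper}
u_0(n)\le\max\sum_{x=1}^Du_k(m_x)+D\log\big(D(n+1)\big),
\end{equation}
where the maximum is over non-negative integers $m_x$ with
$\sum_xm_x\le n/\lambda+2D$.
If $m\ge1$ and $n\ge\lambda D(m+1)$, then
\begin{equation}
\label{eqn:lower}
u_0(n)\ge Du_k(m)-\kappa\lambda D.
\end{equation}
\end{proposition}
\begin{proof}
Note that $D_1+\dots+D_k\le2D$. An element of $B_0(n)$ is determined by a
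permutation of $D$ points and by $D$ sections in $G_k$. Applying
Lemma~\ref{lem:upper} at each of the levels $0,\dots,k-1$, we find that these
sections lie in sets $B_k(m_x)$, where $m_x\le n$ and
$\sum_xm_x\le n/\lambda+D_1+\dots+D_k$. There are at most $D^D$ permutations and
$(n+1)^D$ vectors $(m_x)$. This proves~(\ref{eqn:upper}).

For the second statement, define $n_k:=m$ and
$n_j:=\lceil d_jn_{j+1}/\rho_j\rceil$ for $j<k$.
Then $n_j+1\le(d_j/\rho_j)(n_{j+1}+1)$, and so $n_0\le\lambda D(m+1)$.
By Lemma~\ref{lem:lower},
\begin{equation*}
u_0(n_0)\ge Du_k(m)-\sum_{j=1}^kD_j\big(\log|A_j|+2\log|P_j|\big).
\end{equation*}
Since $P_j$ is a quotient of $A_{j-1}$, each bracket is at most
$\kappa\lambda/2$, by~(\ref{eqn:rbounds}).
\end{proof}

\section{Growth}
\label{sec:growth}

Fix a stage $i$, and let its first belt be level $k$. So level $k+1$ is a
throttle, level $k+2$ is a belt, and level $k+3$ is an amplifier. We write
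\begin{equation*}
D:=D_k,\qquad\lambda:=\lambda_k,\qquad L:=D^2,\qquad N:=L/2,
\qquad\alpha:=\log|A_k|.
\end{equation*}
In this section, the constants implied by $O(\cdot)$ depend only on $\omega$ and
$i$. In particular, they do not depend on any of the numbers $K_1,K_2,\dots$.
Observe that $P_{k+1}$ and $P_{k+2}$ have order $O(1)$, and that
$\log|A_{k+j}|=\alpha+O(1)$ for $j\in\{1,2,3\}$.

We begin by finding a single radius at which the growth of $G_{k+1}$ pauses.

\begin{lemma}
\label{lem:pause}
There is an integer $c\ge1$, depending only on $i$, such that if $L\ge c$, then
\begin{equation*}
u_{k+1}(c)=\alpha c+O(1)\qquad\text{and}\qquad u_{k+1}(c+1)=\alpha c+O(1).
\end{equation*}
\end{lemma}
\begin{proof}
Let $M(n)$ be the largest value of $\sum_xm_x$ among words with $n$ steps at
level $k+1$. The counters depend only on how the tokens move, so the function $M$
depends only on $i$. As there is just one home dock, $M(n)\le n$. We have
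$M(1)=1$, whereas $M(n)<n$ for large $n$, by Lemma~\ref{lem:upper}.
Let $c+1$ be the least $n$ with $M(n)<n$. Then $M(c)=c$ and $M(c+1)\le c$.

We claim that
\begin{equation}
\label{eqn:free}
u_{k+2}(m)=\alpha m+O(1)\qquad\text{for $0\le m\le c$.}
\end{equation}
The upper bound is obtained by counting words. For the lower bound, start a sweep
of the second belt at every step. Since $m\le L$, the first $m$ steps put $m$
different tokens on the home dock. Each of them may be given any letter of
$A_{k+3}$, and Lemma~\ref{lem:faithful} applies.

An element of $B_{k+1}(c+1)$ has its sections in sets $B_{k+2}(m_x)$ with
$\sum_xm_x\le c$. There are $O(1)$ possibilities for the permutation and for the
vector $(m_x)$. So $u_{k+1}(c+1)\le\alpha c+O(1)$.

Now take a word with $c$ steps and $\sum_xm_x=c$. Without changing the movement
of the tokens, we may change the delivered letters at will. In this way we obtain
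every family of sections in $\prod_xC_{k+2}(m_x)$.
By~(\ref{eqn:core}) and~(\ref{eqn:free}), we get $u_{k+1}(c)\ge\alpha c-O(1)$.
The result follows since $u_{k+1}$ is non-decreasing.
\end{proof}

From now on we assume that $L\ge c$. The purpose of the first belt is to stretch
this pause. Any error made here will later be multiplied by $D$, so we need to
keep track of how the sections begin and end.
For $j\ge0$, define the subsets
\begin{equation*}
\Pi_j:=A_{k+1}P_{k+1}A_{k+1}\cdots
\qquad\text{and}\qquad
\Pi'_j:=P_{k+1}A_{k+1}P_{k+1}\cdots
\end{equation*}
of $G_{k+1}$, each product having $j$ factors.
Let $v(j):=\log|\Pi_j|+\log|\Pi'_j|$, and extend $v$ to $[0,\infty)$ by linear
interpolation.

\begin{lemma}
\label{lem:belt}
We have $u_k(Lc)\ge Nv(2c)$ and, for every $n$,
\begin{equation*}
u_k(n)\le Nv(n/N)+\log(2L^3).
\end{equation*}
\end{lemma}
\begin{proof}
Number the positions as in the proof of Lemma~\ref{lem:lower}, and place them
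around a regular polygon in the order
\begin{equation*}
1,2,4,6,\dots,L,L-1,\dots,5,3.
\end{equation*}
The generators of $P_k$ and $U_k$ are reflections of this polygon, and the two
docks are opposite vertices. Take a word with $n$ steps, and let $z_t$ be the
token on the home dock at step $t$. Then the token opposite $z_t$ is on the far
dock, and $z_{t+1}$ is equal or adjacent to $z_t$.

Consider a pair of opposite tokens, and list the steps at which $z_t$ belongs to
this pair. Divide the list into maximal runs on which $z_t$ is constant.
Suppose there are $j$ runs. Then the token of the pair that reaches the home dock
first has its section in $\Pi_j$, and the other has its section in $\Pi'_j$.
Write $n=qN+b$ with $0\le b<N$. Consecutive runs are at least $N$ steps apart.
So $j\le q+1$, with equality only if the pair contains one of $z_1,\dots,z_b$.

Prolong the walk $(z_t)$, if necessary, until it has taken $N$ different values.
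Its first $b$ different values form an arc $I$ of the polygon, and its first $N$
different values form an arc $J$. Each pair has exactly one token in $J$, and the
walk reaches this token before the other. Therefore, once $I$ and $J$ are known,
each of the $b$ pairs meeting $I$ has at most $e^{v(q+1)}$ possibilities for its
sections, and each other pair has at most $e^{v(q)}$.
There are at most $L^2$ choices for the arcs and $2L$ for the permutation.
This gives the upper bound.

If a sweep starts at every step, then $z_t$ travels steadily around the polygon.
After $Lc$ steps every pair has $2c$ runs. Since all the delivered letters can be
chosen independently, we get the lower bound.
\end{proof}

We next show that the pause cannot be avoided by shortening some of the counters
and lengthening others.

\begin{lemma}
\label{lem:redistribute}
We have $v(2c)=2\alpha c+O(1)$. Moreover, there is a positive constant
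$\beta=O(1)$ with the following property.
If $\alpha\ge8\beta(c+1)$, and $y_1,\dots,y_D\ge-2c$ are real numbers with
$\sum_xy_x\le1/2$, then
\begin{equation*}
\sum_{x=1}^D\big(v(2c+y_x)-v(2c)\big)\le\beta.
\end{equation*}
\end{lemma}
\begin{proof}
The first statement follows from Lemma~\ref{lem:pause} and~(\ref{eqn:core}).
By the same lemma and subadditivity,
\begin{equation*}
u_{k+1}(n)\le\alpha n-\alpha\Big\lfloor\frac n{c+1}\Big\rfloor+O(n+1)
\qquad\text{for all $n\ge0$.}
\end{equation*}
Also, $v(j)\le u_{k+1}(\lceil j/2\rceil)+u_{k+1}(\lfloor j/2\rfloor)$.
Write $y^+:=\max(y,0)$, and define $\psi(j):=\lceil j^+/(2c+2)\rceil$ for
$j\in\Z$. For $j\ge1$, we have
$\lfloor(c+\lceil j/2\rceil)/(c+1)\rfloor=\psi(j)$. So there is a positive
$\beta=O(1)$ such that
\begin{equation}
\label{eqn:tilt}
v(2c+y)-v(2c)\le\alpha y+\beta|y|-\alpha\psi(y)
\end{equation}
for all non-zero integers $y\ge-2c$. This holds trivially for $y=0$.
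It therefore holds for all real $y\ge-2c$ once $\psi$ is extended by linear
interpolation.

Observe that $\psi(y)\ge\min(y^+,1)$ and $\psi(y)\ge y^+/(2c+2)$.
Setting $Y:=\sum_xy_x^+$ and $\Psi:=\sum_x\psi(y_x)$, we deduce that
\begin{equation*}
\Psi\ge\min(Y,1)\qquad\text{and}\qquad\Psi\ge\frac Y{2c+2}.
\end{equation*}
Since $|y|=2y^+-y$, it follows from~(\ref{eqn:tilt}) that the sum in the
statement is at most
\begin{equation*}
(\alpha-\beta)\min(Y,1/2)+2\beta Y-\alpha\Psi.
\end{equation*}
If $Y\le1$, then $\Psi\ge Y$, and this is at most $\beta Y\le\beta$.
If $Y>1$, then $\Psi\ge1/2+Y/(4c+4)$, and it is at most
$2\beta Y-\alpha Y/(4c+4)\le0$.
\end{proof}

\begin{theorem}
\label{thm:main}
For every real number $\omega>1$, there is a group $G$ with a finite symmetric
generating set $S$ such that $\omega(G,S)=\omega$ and
\begin{equation*}
|B(n+1)|\le\big(1+n^{-1/30}\big)\,|B(n)|
\qquad\text{for infinitely many $n$.}
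\end{equation*}
\end{theorem}
\begin{proof}
We take $G=G_0$ and $S=B_0(1)$, and choose the numbers $K_i$ in turn.
Suppose that $K_1,\dots,K_{i-1}$ have been chosen. The estimates of this section
hold however the later numbers are chosen. As $K_i$ increases, $D$, $\lambda$, and
$\alpha$ tend to infinity, while $c$ and $\beta$ stay fixed. So we may assume that
$L\ge c$, that $\alpha\ge8\beta(c+1)$, and that $D\ge64$. Define
\begin{equation*}
n_-:=\big\lceil\lambda D(Lc+1)\big\rceil
\qquad\text{and}\qquad
n_+:=\big\lfloor\lambda(DLc+L/4-2D)\big\rfloor.
\end{equation*}
Since $L=D^2$ and $1\le\lambda\le D$, we have $n_+-n_-\ge\lambda L/5$ and
$n_+=O(D^4)$.

By~(\ref{eqn:lower}) and Lemma~\ref{lem:belt},
\begin{equation}
\label{eqn:start}
u_0(n_-)\ge DNv(2c)-\kappa\lambda D\ge DNv(2c)-O(L).
\end{equation}
Now apply~(\ref{eqn:upper}) with $n=n_+$. The vectors $(m_x)$ that occur there
satisfy $\sum_xm_x\le DLc+N/2$. So the numbers $y_x:=m_x/N-2c$ have sum at most
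$1/2$. From Lemmas~\ref{lem:belt} and~\ref{lem:redistribute}, we get
\begin{equation}
\label{eqn:end}
\begin{split}
u_0(n_+)&\le DNv(2c)+\beta N+D\log\big(2L^3D(n_++1)\big)\\
&\le DNv(2c)+O(L).
\end{split}
\end{equation}
Thus $u_0$ increases by $O(L)$ over an interval of length at least $\lambda L/5$.
Hence there is an integer $n$ with $n_-\le n<n_+$ and
\begin{equation*}
u_0(n+1)-u_0(n)=O(1/\lambda).
\end{equation*}
We have $\lambda\ge(3/2)^{K_i}$ and $n=O(D^4)$, and $D$ is $14^{K_i}$ times a
number determined by the earlier stages. Since $14^{4/30}<3/2$, we conclude that
$|B(n+1)|\le(1+n^{-1/30})|B(n)|$ provided $K_i$ is large enough.
Each stage supplies such a radius, and these radii tend to infinity.

It remains to find the growth rate. From~(\ref{eqn:start}), (\ref{eqn:end}),
and Lemma~\ref{lem:redistribute}, we have $u_0(n_-)=\alpha DLc+O(DL)$.
Also, $n_-=\lambda DLc\,(1+O(1/L))$ and $\alpha=O(\lambda)$. So
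\begin{equation*}
\frac{u_0(n_-)}{n_-}=\frac\alpha\lambda+O(1/\lambda).
\end{equation*}
We take $K_i$ large enough that the error here is at most $1/i$.
By~(\ref{eqn:limit}), the left-hand side then converges to $\log\omega$ as $i$
tends to infinity. But $u_0(n)/n$ converges to $\log\omega(G,S)$, and so
$\omega(G,S)=\omega$.
\end{proof}

We finish with the restrictions that apply to every group of exponential growth.
The first is a standard isoperimetric estimate.

\begin{proposition}
Let $G$ have exponential growth. Then $|B(n+1)|/|B(n)|\ge1+1/(2n+1)$ for all
$n$. If $(B(n_i))$ is a F\o lner sequence, then the set of radii $n_i$ has
density zero.
\end{proposition}
\begin{proof}
Let $g=s_1\cdots s_{2n+1}$ be an element of length $2n+1$. Then $B(n)g$ is
disjoint from $B(n)$, and so
\begin{equation*}
|B(n)|=|B(n)g\setminus B(n)|\le\sum_{j=1}^{2n+1}|B(n)s_j\setminus B(n)|
\le(2n+1)\,|B(n+1)\setminus B(n)|.
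\end{equation*}

For the second statement, write $u(n):=\log|B(n)|$ and $h:=\log\omega(G,S)>0$.
Given $\epsilon>0$, choose $r\ge1$ with $u(r)\le(1+\epsilon)hr$. By subadditivity,
each of the increments $u(n+r)-u(n)$ is at most $(1+\epsilon)hr$.
Their average over $n<m$ tends to $hr$ as $m$ tends to infinity.
Along the sequence $(n_i)$ they tend to zero, because each sphere is at most $|S|$
times as large as the previous one. So the upper density $\delta$ of the radii
$n_i$ satisfies $(1-\delta)(1+\epsilon)\ge1$. As $\epsilon$ is arbitrary,
$\delta=0$.
\end{proof}

\end{document}
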